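\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Tl}{\widetilde{T}}

\title{Bounded comparison and $\Z$-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an exact $\Cs$-algebra without elementary subquotients is pure as soon as its traces determine Cuntz comparison up to a fixed matrix amplification. Combined with recent theorems on absorption and nuclear dimension, this gives the Toms--Winter conjecture without simplicity: for separable nuclear $\Cs$-algebras without elementary subquotients, finite nuclear dimension, $\Z$-stability and almost unperforation of the Cuntz semigroup are equivalent.
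\end{abstract}

\maketitle

\renewcommand*{\thetheorem}{\Alph{theorem}}

\section*{Introduction}

In a II$_1$ factor, projections are compared by their traces, and every projection can be cut into any number of equivalent pieces (\cite{MvN}). The $\Cs$-algebraic counterparts of these facts are almost unperforation and almost divisibility of the Cuntz semigroup, and a $\Cs$-algebra with both properties is called \emph{pure} (\cite{Wi}). The Toms--Winter conjecture predicted that, for simple, separable, nuclear, non-elementary $\Cs$-algebras, the first property already forces tensorial absorption of the Jiang--Su algebra $\Z$.

Building on \cite{CETW}, Castillejos and Evington proved that a simple, separable, nuclear $\Cs$-algebra $A$ is $\Z$-stable if it has stabilised property $\Gamma$ and $\Cu(A)\cong\Cu(A\otimes\Z)$ (\cite[Theorem A]{CE}). The conjecture itself has now been proved, by Thiel and by Evington, Hua, Schafhauser, Seth, Tikuisis and White (\cite{Th,EHSSTW}), and in a preprint of OpenAI (\cite{OA1}).

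Beyond the simple setting, one replaces non-elementarity by the necessary condition that $A$ is \emph{nowhere scattered}, i.e.\ that no quotient of $A$ has a non-zero elementary ideal (\cite{TV1}). For separable, nuclear, nowhere scattered $\Cs$-algebras, $\Z$-stability is equivalent to finite nuclear dimension by \cite{OA2}, and to $\Cu(A)\cong\Cu(A\otimes\Z)$ by \cite{OA1}. Thiel has shown that an exact $\Cs$-algebra with almost unperforated Cuntz semigroup is pure \emph{provided} it has the Global Glimm Property (\cite{Th}). Whether nowhere scattered $\Cs$-algebras have that property is the open Global Glimm Problem (\cite{TV2}). Thus the existing routes from comparison to $\Z$-stability for general non-simple algebras require a divisibility hypothesis.

In this paper, we remove that hypothesis, and we also weaken the comparison hypothesis. We say that $A$ has \emph{bounded comparison amplitude} (cf.\ \cite{APRT}) if there is $M\in\N$ such that, for all $a,b\in(A\otimes\K)_+$,
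\[
 d_\tau(a)\leq d_\tau(b)\text{ for all lower semicontinuous traces }\tau
 \quad\Longrightarrow\quad a\precsim b\otimes 1_M.
\]
For exact $\Cs$-algebras, almost unperforation gives this with $M=2$.

\begin{theorem}\label{thm:Main}
Let $A$ be a separable, nuclear, nowhere scattered $\Cs$-algebra. If $A$ has bounded comparison amplitude, then $A$ is $\Z$-stable.
\end{theorem}

Both regularity hypotheses are necessary for $\Z$-stability. Compared with \cite[Theorem A]{CE}, simplicity and stabilised property $\Gamma$ are no longer assumed, and only a coarse form of comparison is kept from the Cuntz semigroup. The last step of the proof is the absorption theorem of \cite{OA1}, recalled as Theorem \ref{thm:OA} below. Our contribution is the following result, whose proof does not depend on that preprint.

\begin{theorem}\label{thm:Pure}
An exact $\Cs$-algebra is pure if and only if it is nowhere scattered and has bounded comparison amplitude.
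\end{theorem}

The proof has two main steps. First we find finitely many almost full elements whose ranks are small \emph{on average}, and we show that they have a common almost full lower bound, up to a constant that does not depend on how many there are. This uses a rounding argument from \cite{Th,OA1}, and it already settles the almost unperforated case. Secondly, we glue local square-zero elements into a global one. Cancellation between the summands is excluded because it would exhibit $\Cs(\F_2)$ as a subquotient of an exact $\Cs$-algebra. Pureness is then reached through the dimension reduction theorem of Antoine, Perera, Thiel and Vilalta (\cite{APTV}).

When all traces take only the values $0$ and $\infty$, Theorem \ref{thm:Pure} says that exact weakly purely infinite $\Cs$-algebras are purely infinite. This was proved in \cite{OA3}, and that statement suggested the use of exactness in our second step. We have not compared the two proofs, and we claim no novelty in the traceless case.

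Together with \cite{Ro,Rob,OA1,OA2}, our results give the Toms--Winter conjecture without simplicity. The new implications are those from (iii), (iv) and (v) to (ii).

\begin{theorem}\label{thm:TW}
For a separable, nuclear, nowhere scattered $\Cs$-algebra $A$, the following are equivalent:
\begin{enumerate}[(i)]
\item $A$ has finite nuclear dimension,
\item $A$ is $\Z$-stable,
\item $\Cu(A)$ is almost unperforated,
\item $\Cu(A)$ has $m$-comparison for some $m$,
\item $A$ has bounded comparison amplitude.
\end{enumerate}
\end{theorem}

\subsection*{Structure of the paper.} Section 1 collects background material. In Section 2, we construct almost full elements of small rank and treat the almost unperforated case. Section 3 establishes the Global Glimm Property. Theorems \ref{thm:Main}, \ref{thm:Pure} and \ref{thm:TW} are proved in Section 4.

\numberwithin{theorem}{section}

\section{Preliminaries}

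\subsection{Notation}\label{sub:notation}
For $a\in A_+$, put $\her(a)=\overline{aAa}$. Ideals are closed and two-sided. We write $\Irr(A)$ for the space of classes of irreducible representations of $A$. For $a\in A$, the function $\pi\mapsto\|\pi(a)\|$ is lower semicontinuous on $\Irr(A)$, and $\{\pi:\|\pi(a)\|\geq\epsilon\}$ is compact for $\epsilon>0$ (\cite[Section 3.3]{Di}). Compact sets need not be Hausdorff. We often use that a strictly positive lower semicontinuous function on a compact set has a strictly positive lower bound.

A \emph{cone} is a completely positive contractive order zero map $\phi$ defined on a matrix algebra $\M_k$. Cones correspond to $^*$-homomorphisms on $C_0(0,1]\otimes\M_k$, so they have a functional calculus $f(\phi)$ (\cite{WZ}) and lift along quotient maps (\cite[Theorem 4.9]{Lo}).

Exactness, nowhere scatteredness and properties of $\Cu(A)$ are invariant under stabilisation. Up to the end of Section \ref{sub:comparison}, we therefore assume in all proofs that $A$ is stable.

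\subsection{The Cuntz semigroup}
We refer to \cite{APT} for background. Recall that $[(a-\epsilon)_+]\ll[a]$ for $\epsilon>0$, that these classes have supremum $[a]$, and that $\ll$ is additive and admits interpolation. Put $\infty y=\sup_n ny$. Then $[a]\leq\infty[b]$ if and only if $a$ lies in the ideal generated by $b$. By \cite[Lemma 2.2]{KR}, if $[a]\leq[b_1]+\dots+[b_n]$ and $\epsilon>0$, then
\begin{equation}\label{eq:decomp}
 (a-\epsilon)_+=\sum_{i=1}^n d_i^*b_id_i\quad\text{for some }d_1,\dots,d_n\in A.
\end{equation}
We shall also use the following property (\cite[Chapter 4]{APT}).
\begin{itemize}
\item[(O5)] If $y+z\leq x$, $y'\ll y$ and $z'\ll z$, then there is $d$ with $y'+d\leq x\leq y+d$ and $z'\leq d$.
\end{itemize}

\begin{lemma}\label{lem:compress}
Suppose that $y'\ll y\leq n[b]+r$ in $\Cu(A)$. Then there is $s\in\her(b)_+$ with $[s]\leq ny$ and $y'\ll n[s]+r$.
\end{lemma}
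\begin{proof}
Write $y=[a]$ and choose $\epsilon>0$ with $y'\ll[(a-\epsilon)_+]$. By \eqref{eq:decomp}, we have $(a-\epsilon)_+=a_0+\sum_{i=1}^n d_i^*bd_i$, where $a_0\geq0$ and $[a_0]\leq r$. Put $s_i=b^{1/2}d_id_i^*b^{1/2}$ and $s=\sum_is_i$. The class $[s_i]=[d_i^*bd_i]$ is below both $y$ and $[s]$. Hence $[s]\leq ny$ and $[(a-\epsilon)_+]\leq n[s]+r$.
\end{proof}

\subsection{Traces and comparison}\label{sub:traces}
Let $\Tl(A)$ be the set of all lower semicontinuous traces $A_+\to[0,\infty]$, densely defined or not. For $x=[a]$, the \emph{rank} of $x$ is the function $\hat x(\tau)=d_\tau(a)=\lim_n\tau(a^{1/n})$ on $\Tl(A)$. Inequalities between ranks are meant pointwise.

\begin{definition}
We say that $A$ has \emph{comparison amplitude at most $M$} if $\hat x\leq\hat y$ implies $x\leq My$ for all $x,y\in\Cu(A)$. It has \emph{strict comparison by traces} if $x\leq y$ whenever $\hat x\leq\gamma\hat y$ for some $\gamma\in(0,1)$.
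\end{definition}

The semigroup $\Cu(A)$ has \emph{$m$-comparison} if $x\leq y_0+\dots+y_m$ whenever each $y_j$ satisfies $(k+1)x\leq ky_j$ for some $k$. It is \emph{$n$-almost divisible} if, for all $x'\ll x$ and $k\in\N$, there is $y$ with $ky\leq x$ and $x'\leq(k+1)(n+1)y$. The cases $m=0$ and $n=0$ are almost unperforation and almost divisibility.

Strict comparison by traces implies almost unperforation, and comparison amplitude at most $2$. If $A$ is exact, then every functional on $\Cu(A)$ comes from $\Tl(A)$, by Haagerup's theorem (\cite{Ha}; see \cite[Section 4]{ERS}). In that case almost unperforation is equivalent to strict comparison by traces (\cite[Proposition 6.2]{ERS}), and $m$-comparison implies comparison amplitude at most $2(m+1)$ (\cite{APRT}).

\begin{theorem}[{\cite[Theorem 5.7]{APTV}}]\label{thm:APTV}
If $\Cu(A)$ has $m$-comparison and is $n$-almost divisible for some $m$ and $n$, then $A$ is pure.
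\end{theorem}

If $d_\tau(a)<\infty$, then $\tau$ induces a positive tracial functional on $\her(a)$ of norm $d_\tau(a)$. The next lemma is a standard minimax argument.

\begin{lemma}\label{lem:minimax}
Let $a\in A_+$ and $\eta>0$, and let $\mathcal H$ be a set of self-adjoint elements of $\her(a)$. Suppose that each positive tracial functional $\tau$ on $\her(a)$ with $\|\tau\|\leq1$ satisfies $\tau(h)<\eta$ for some $h\in\mathcal H$. Then there are $h_1,\dots,h_L\in\mathcal H$, not necessarily distinct, such that
\[
 \frac1L\sum_{l=1}^L\tau(h_l)\leq\eta\,d_\tau(a)\quad\text{for all }\tau\in\Tl(A)\text{ with }d_\tau(a)<\infty.
\]
\end{lemma}
\begin{proof}
The functionals in the hypothesis form a compact convex set $X$. Suppose that no convex combination of elements of $\mathcal H$ is strictly below $\eta$ on $X$. The Hahn--Banach theorem in $C(X,\mathbb R)$ then gives a probability measure on $X$ for which every $h\in\mathcal H$ has integral at least $\eta$. Its barycentre contradicts the hypothesis. So such a combination exists, and its coefficients can be taken rational. The result follows by homogeneity.
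\end{proof}

\subsection{Rounding}
The following lemma is due to Thiel (\cite[Lemma 2.2 and Proposition 4.1]{Th}), and it appears for simple algebras in \cite{OA1}. We include the short proof.

\begin{lemma}\label{lem:round}
Let $x'\ll x\leq\infty[c]$ and $\alpha>0$. Then there is $b\in\her(c)_+$ such that the finite sum $r=\sum_{k\geq1}[(b-k)_+]$ satisfies $r\ll r+[b]$ and
\[
 \hat r\leq\alpha\hat x,\qquad \alpha\hat x'\leq\hat r+\widehat{[b]}.
\]
\end{lemma}
\begin{proof}
Write $x=[a]$ and choose $\epsilon>0$ with $x'\leq[(a-\epsilon)_+]$. Let $f:[0,\infty)\to[0,1]$ be continuous, zero on $[0,\epsilon/2]$ and one on $[\epsilon,\infty)$. Since $[(a-\epsilon/4)_+]$ is below a finite multiple of $[c]$, functional calculus and \eqref{eq:decomp} give $\alpha f(a)=\sum_id_i^*cd_i$, a finite sum. Put $b=\sum_ic^{1/2}d_id_i^*c^{1/2}$. For $\tau\in\Tl(A)$, we have $\tau(b)=\alpha\tau(f(a))$, which lies between $\alpha\hat x'(\tau)$ and $\alpha\hat x(\tau)$. On the other hand,
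\[
 \tau(b)=\int_0^\infty d_\tau((b-t)_+)\,dt
\]
has a decreasing integrand, so it lies between $\hat r(\tau)$ and $\hat r(\tau)+d_\tau(b)$. Finally, $[(b-k)_+]\ll[(b-k+1)_+]$ for $k\geq1$, so $r\ll r+[b]$.
\end{proof}

\subsection{Nowhere scattered algebras}
A $\Cs$-algebra is nowhere scattered if and only if no hereditary subalgebra has a finite-dimensional irreducible representation (\cite[Theorem 3.1]{TV1}). We need two well-known consequences.

\begin{lemma}\label{lem:cones}
Let $B$ be a hereditary subalgebra of a nowhere scattered $\Cs$-algebra $A$, and let $k\in\N$.
\begin{enumerate}[(i)]
\item If $\pi\in\Irr(A)$ and $\pi(B)\neq0$, then there is a cone $\phi:\M_k\to B$ with $\|\pi(\phi(1))\|=1$.
\item If $\tau$ is a positive tracial functional on $B$ and $\delta>0$, then there is a cone $\phi:\M_k\to B$ with $\tau(\phi(1))>\|\tau\|-\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
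(i): The algebra $B$ acts irreducibly on its essential subspace, which is infinite-dimensional. Let $P$ project onto a $k$-dimensional subspace of it. By Kadison's transitivity theorem, $b\mapsto\pi(b)P$ maps $\{b\in B:\pi(b)P=P\pi(b)\}$ onto $\M_k$. Lift the identity map of $\M_k$ to a cone.

(ii): We may assume that $\tau\neq0$. The finite von Neumann algebra $\pi_\tau(B)''$ has no type I summand, since $B$ has no finite-dimensional irreducible representations. It therefore contains $\M_k$ unitally. By Kaplansky's density theorem, it is a quotient of the $\Cs$-algebra of bounded sequences in $B$ whose images converge in $\|\cdot\|_{2,\tau}$. Lifting $\M_k$ gives cones $\phi_n$ with $\tau(\phi_n(1))\to\|\tau\|$.
\end{proof}

A $\Cs$-algebra has the \emph{Global Glimm Property} if, for all $a\in A_+$ and $\epsilon>0$, there is $w\in\her(a)$ with $w^2=0$ such that $(a-\epsilon)_+$ lies in the ideal generated by $w$. By \cite[Theorem 3.6]{TV2}, this holds if and only if, for all $x'\ll x$ in $\Cu(A)$ and $k\in\N$, there is $y$ with $ky\leq x$ and $x'\ll\infty y$. In particular, it holds for pure $\Cs$-algebras. It implies nowhere scatteredness (\cite{TV2}).

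\section{Almost full elements of small rank}

In this section, we show that a nowhere scattered $\Cs$-algebra with bounded comparison amplitude has what Thiel calls the tracial Global Glimm Property (\cite[Theorem 4.2]{Th}). Exactness is not needed.

\subsection{Small ranks on average}
The first lemma does not involve comparison.

\begin{lemma}\label{lem:average}
Let $A$ be nowhere scattered, let $x'\ll x$ in $\Cu(A)$ and let $\eta>0$. Then there are $w_1,\dots,w_L\in\Cu(A)$ such that $x'\leq\infty w_l$ for every $l$ and $\frac1L\sum_{l}\hat w_l\leq\eta\hat x$.
\end{lemma}
\begin{proof}
Write $x=[a]$ and $B=\her(a)$. Let $\mathcal H$ be the set of positive contractions $h\in B$ with $x'\leq\infty[(h-\frac12)_+]$. Let $\tau$ be a positive tracial functional on $B$ with $\|\tau\|\leq1$. We claim that $\tau(h)<\eta/2$ for some $h\in\mathcal H$.

Choose $k>\max\{1,8/\eta\}$. By Lemma \ref{lem:cones}(ii), there is a cone $\phi:\M_k\to B$ with $\tau(\phi(1))>\|\tau\|-\eta/8$. Working in the unitisation of $B$, put
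\[
 p=\phi(1-e_{11}),\qquad q=(1-2p)_+,\qquad w=qaq\in B.
\]
Suppose that $\pi\in\Irr(B)$ annihilates $w$. As $\pi(a)$ is injective, we get $\pi(q)=0$, so $\pi(p)$ is invertible. But $p\phi(e_{11})=0$, so $\pi(\phi(e_{11}))=0$. Then $\pi\circ\phi=0$ and $\pi(p)=0$, a contradiction. Thus $w$ is full in $B$.

The support projection of $q$ is at most $2(1-p)$, so
\[
 d_\tau(w)\leq2\Big(\|\tau\|-\frac{k-1}{k}\tau(\phi(1))\Big)\leq2\Big(\frac1k+\frac\eta8\Big)<\frac\eta2.
\]
Since $x'\ll x\leq\infty[w]$, the element $h=\min\{w/\delta,1\}$ belongs to $\mathcal H$ for small $\delta>0$. As $\tau(h)\leq d_\tau(w)$, the claim follows.

Now take $h_1,\dots,h_L$ from Lemma \ref{lem:minimax} and put $w_l=[(h_l-\frac12)_+]$. Then $\hat w_l(\tau)\leq2\tau(h_l)$, which gives the required inequality when $\hat x(\tau)<\infty$. Otherwise there is nothing to prove.
\end{proof}

\subsection{Common lower bounds}
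The next lemma is a quantitative relative of the ideal-filteredness of \cite{TV2}. Its asymmetry is essential: nothing is lost on the side of $z$, so it can be iterated indefinitely.

\begin{lemma}\label{lem:key}
Let $A$ have comparison amplitude at most $M$. Suppose that $v'\ll v$, $v\leq\infty y$ and $v\leq\infty z$ in $\Cu(A)$. Then there is $c\in\Cu(A)$ with
\[
 c\leq z,\qquad \hat c\leq(M+1)\hat y,\qquad v'\leq\infty c.
\]
\end{lemma}
\begin{proof}
Choose $v'\ll v''\ll v$ and $n$ with $v''\leq ny$. By Lemma \ref{lem:compress}, there is $t\leq y$ with $t\leq nv''$ and $v'\ll nt$. In particular, $t\leq\infty z$. Choose $t'\ll t''\ll t$ with $v'\leq nt'$.

Write $z=[a]$. Lemma \ref{lem:round} gives $b\in\her(a)_+$ such that $r=\sum_{k\geq1}[(b-k)_+]$ satisfies
\[
 \hat r\leq\hat t\leq\hat y,\qquad\hat t''\leq\hat r+\hat z.
\]
Hence $t''\leq Mz+Mr$. By Lemma \ref{lem:compress}, there is $s\in\her(a)_+$ with $[s]\leq Mt''\leq My$ and $t'\leq M[s]+Mr$. Put
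\[
 c=[s+(b-1)_+].
\]
Both summands lie in $\her(a)$, so $c\leq z$. Also $c\leq[s]+r$, so $\hat c\leq(M+1)\hat y$. Finally, $r\leq\infty[(b-1)_+]\leq\infty c$ and $[s]\leq c$. Therefore $v'\leq nt'\leq\infty c$.
\end{proof}

\begin{proposition}\label{prop:small}
Let $A$ be nowhere scattered with bounded comparison amplitude. For all $x'\ll x$ in $\Cu(A)$ and $\eta>0$, there is $c\in\Cu(A)$ with $\hat c\leq\eta\hat x$ and $x'\ll\infty c$.
\end{proposition}
\begin{proof}
Let $M$ bound the comparison amplitude and choose $x'\ll v_0\ll x$. By Lemma \ref{lem:average}, there are $w_1,\dots,w_L$ with $v_0\leq\infty w_l$ and $\frac1L\sum_l\hat w_l\leq\frac{\eta}{M+1}\hat x$. Interpolate
\[
 x'\ll v_L\ll\dots\ll v_1\ll v_0
\]
and put $c_0=x$. For $l=1,\dots,L$ in turn, apply Lemma \ref{lem:key} to $v_l\ll v_{l-1}$, with $y=w_l$ and $z=c_{l-1}$. This gives $c_l$ such that
\[
 c_l\leq c_{l-1},\qquad\hat c_l\leq(M+1)\hat w_l,\qquad v_l\leq\infty c_l.
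\]
Then $c=c_L$ satisfies $x'\ll\infty c$, and $\hat c\leq(M+1)\hat w_l$ for \emph{every} $l$. Averaging over $l$ gives $\hat c\leq\eta\hat x$.
\end{proof}

As in \cite{Th}, elements of small rank allow us to approximate multiples of ranks.

\begin{corollary}\label{cor:ranks}
Let $A$ be nowhere scattered with bounded comparison amplitude. For all $x'\ll x$ in $\Cu(A)$ and $\alpha,\eta>0$, there are $y'\ll y$ with
\[
 \alpha\hat x'\leq\hat y\leq\hat y'+\eta\hat x\leq(\alpha+\eta)\hat x.
\]
\end{corollary}
\begin{proof}
Choose $x'\ll x''\ll x$ and, by Proposition \ref{prop:small}, a class $c$ with $\hat c\leq\eta\hat x$ and $x''\leq\infty c$. Apply Lemma \ref{lem:round} to $x'\ll x''$ and a representative of $c$, and put $y'=r$ and $y=r+[b]$.
\end{proof}

This is already enough in the presence of strict comparison.

\begin{theorem}\label{thm:strict}
Let $A$ be a nowhere scattered $\Cs$-algebra with strict comparison by traces. For every $x\in\Cu(A)$ and $N\in\N$, there is $u\in\Cu(A)$ with $Nu\leq x\leq(N+1)u$. In particular, $A$ is pure.
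\end{theorem}
\begin{proof}
Fix $\alpha\in(\frac1{N+1},\frac1N)$ and numbers $0<\alpha_1<\alpha_2<\cdots$ converging to $\alpha$. Write $x=\sup_jx_j$ with $x_j\ll x_{j+1}$. By Corollary \ref{cor:ranks}, there are $y_j$ with
\[
 \alpha_{2j}\hat x_j\leq\hat y_j\leq\alpha_{2j+1}\hat x_{j+1}.
\]
Then $\hat y_j\leq\frac{\alpha_{2j+1}}{\alpha_{2j+2}}\hat y_{j+1}$, so $y_j\leq y_{j+1}$. The supremum $u$ of this sequence has rank $\alpha\hat x$. Since $N\alpha<1<(N+1)\alpha$, strict comparison gives $Nu\leq x\leq(N+1)u$.
\end{proof}

\section{The Global Glimm Property}

Without strict comparison, an element of small rank need only fit into $M$ copies of a given hereditary subalgebra. We now use exactness to come down to a single copy. Throughout this section, $A$ is exact and nowhere scattered, with comparison amplitude at most $M$.

\subsection{Matrices in general position}

\begin{lemma}\label{lem:general}
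Let $a_1,a_2\in A$ and $\delta>0$. There are $N\in\N$ and unitaries $U_1,U_2\in\M_N$ with the following property. If $\pi$ is a representation of $A$ on $H$ and $\theta:\M_N\to B(H)$ is a cone such that $\pi(a_i)=\theta(U_i)$ for $i=1,2$, then $\|\theta\|<\delta$.
\end{lemma}
\begin{proof}
Let $g_1,g_2$ be the canonical generators of the full group $\Cs$-algebra $\Cs(\F_2)$. This algebra is residually finite-dimensional (\cite{Ch}), so there are unital $^*$-homomorphisms $\rho_n:\Cs(\F_2)\to\M_{N_n}$ with $\|\rho_n(z)\|\to\|z\|$ for all $z$.

Suppose that the pair $(\rho_n(g_1),\rho_n(g_2))$ fails the conclusion for every $n$, as witnessed by $\pi_n$ and $\theta_n$. Put $t_n=\|\theta_n\|\in[\delta,1]$. The range of $\theta_n$ generates $C_0(X_n)\otimes\M_{N_n}$, where $X_n$ is the non-zero spectrum of $\theta_n(1)$. Composing $\pi_n$ with evaluation at $t_n\in X_n$ gives a $^*$-homomorphism
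\[
 \Cs(a_1,a_2)\to\M_{N_n},\qquad a_i\mapsto t_n\rho_n(g_i).
\]
Pass to a subsequence along which $t_n\to t\geq\delta$. We obtain a $^*$-homomorphism from $\Cs(a_1,a_2)$ to $\prod_n\M_{N_n}/\bigoplus_n\M_{N_n}$ that sends $a_i$ to $t\rho(g_i)$, where $\rho$ is the embedding of $\Cs(\F_2)$ induced by $(\rho_n)$. Hence $\Cs(\F_2)$ is a quotient of $\Cs(a_1,a_2)$.

Exactness passes to subalgebras and, by Kirchberg's theorem, to quotients (\cite[Corollary 9.4.3]{BO}). But $\Cs(\F_2)$ is not exact (\cite{Wa}), a contradiction.
\end{proof}

We have no control over the size $N$. The next lemma makes room for it after the hereditary subalgebra and the compact set have been fixed.

\begin{lemma}\label{lem:room}
Let $c\in A_+$ satisfy $[c]=Mz$ for some $z\in\Cu(A)$, and let $\delta>0$ and $N\in\N$. Then there is a cone $\psi:\M_N\to\her(c)$ such that $\|\pi\circ\psi\|=1$ for all $\pi\in\Irr(A)$ with $\|\pi(c)\|\geq\delta$.
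\end{lemma}
\begin{proof}
Choose $z'\ll z$ with $[(c-\delta/2)_+]\leq Mz'$. By Proposition \ref{prop:small}, there is a positive contraction $b$ with $N\widehat{[b]}\leq\hat z$ and $z'\ll\infty[b]$. Then $N[b]\leq Mz=[c]$. Choose $\epsilon>0$ with $z'\leq\infty[(b-\epsilon)_+]$. By \eqref{eq:decomp} in $\M_N(A)$, there is a row $X$ over $A$ with $X^*X=(b-\epsilon)_+\otimes1_N$ and $XX^*\in\her(c)$. If $X=V|X|$ is its polar decomposition, then
\[
 \psi_0(m)=V\big((b-\epsilon)_+\otimes m\big)V^*
\]
is a cone in $\her(c)$ with $\psi_0(e_{11})\sim(b-\epsilon)_+$. So $(c-\delta/2)_+$ lies in the ideal generated by $\psi_0(1)$, and $\pi(\psi_0(1))\neq0$ whenever $\|\pi(c)\|\geq\delta$. By compactness, $\|\pi(\psi_0(1))\|\geq\delta'$ for all these $\pi$ and some $\delta'>0$. Put $\psi=f(\psi_0)$, where $f(t)=\min\{t/\delta',1\}$.
\end{proof}

\subsection{Gluing frames}

\begin{definition}
A \emph{frame} is a tuple $(x_1,x_2,e,c)$ of contractions in $A$, with $e$ and $c$ positive, such that
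\[
 x_1^*x_1=x_2^*x_2=e,\qquad x_1^*x_2=ex_1=ex_2=0,\qquad ec=c,
\]
and $[c]=Mz$ for some $z\in\Cu(A)$. It \emph{covers} $\pi\in\Irr(A)$ if $\pi(c)\neq0$.
\end{definition}

\begin{lemma}\label{lem:frames}
If $B\subseteq A$ is hereditary and $\pi\in\Irr(A)$ is non-zero on $B$, then some frame in $B$ covers $\pi$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cones}(i), there is a cone $\phi:\M_3\otimes\M_M\to B$ with $\|\pi(\phi(1))\|=1$. Index the matrix units of $\M_3$ by $\{0,1,2\}$, and put $f(t)=\min\{2t,1\}$ and $g(t)=(2t-1)_+$. Take
\[
 x_i=f(\phi)(e_{i0}\otimes1),\qquad e=f^2(\phi)(e_{00}\otimes1),\qquad c=g(\phi)(e_{00}\otimes1).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:glue}
Let $Z\subseteq\Irr(A)$ be compact and covered by frames $(x_{j,1},x_{j,2},e_j,c_j)$, $j=1,\dots,n$. Then there are $b_{j,i}\in\her(c_j)$ such that $w=\sum_{j,i}x_{j,i}b_{j,i}$ has the following property: for every $\pi\in Z$, the operator $\pi(w+w^*)$ fails to commute with some $\pi(e_j)$.
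\end{proposition}
\begin{proof}
There is $\delta>0$ such that the compact sets $Z_j=\{\pi:\|\pi(c_j)\|\geq\delta\}$ cover $Z$. For $h\in A$, the function
\[
 \nu(\pi,h)=\max_{1\leq l\leq n}\|\pi(he_l-e_lh)\|
\]
is lower semicontinuous in $\pi$. We choose the $b_{j,i}$ by induction on $j$ so that
\[
 h_j=\sum_{l\leq j}\sum_{i=1}^2\big(x_{l,i}b_{l,i}+b_{l,i}^*x_{l,i}^*\big)
\]
satisfies $\nu(\pi,h_j)>0$ on $Z_1\cup\dots\cup Z_j$. We start from $h_0=0$.

Suppose that $h=h_{j-1}$ has been constructed, and drop the index $j$ from the $j$th frame. By compactness, there is $\delta_0\in(0,1)$ with $\nu(\pi,h)\geq\delta_0$ on $Z_1\cup\dots\cup Z_{j-1}$. Apply Lemma \ref{lem:general} to $a_i=-x_i^*he$ and $\delta_0/8$ to obtain $U_1,U_2\in\M_N$. Lemma \ref{lem:room} then gives a cone $\psi:\M_N\to\her(c)$ with $\|\pi\circ\psi\|=1$ on $Z_j$. Put $b_{j,i}=\psi(U_i)$, so that $h_j=h+y$ with
\[
 y=\sum_{i=1}^2\big(x_i\psi(U_i)+\psi(U_i)^*x_i^*\big).
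\]
The frame relations give $x_i^*ye=\psi(U_i)$.

Let $\pi\in\Irr(A)$ satisfy $\nu(\pi,h+y)=0$. Then $\pi(h+y)$ commutes with $\pi(e)$. As $x_i^*e=0$, it follows that $\pi(x_i^*(h+y)e)=0$, that is,
\[
 \pi(a_i)=\pi(\psi(U_i)),\qquad i=1,2.
\]
By the choice of the unitaries, $\|\pi\circ\psi\|<\delta_0/8$. In particular, $\pi\notin Z_j$. Moreover,
\[
 \nu(\pi,h)=\nu(\pi,y)\leq2\|\pi(y)\|\leq8\|\pi\circ\psi\|<\delta_0,
\]
so $\pi\notin Z_1\cup\dots\cup Z_{j-1}$. This completes the induction.
\end{proof}

\subsection{Square-zero elements}
We shall apply Proposition \ref{prop:glue} twice. The following lemma, valid in any $\Cs$-algebra, links the two applications.

\begin{lemma}\label{lem:split}
Let $g\in A_+$ and let $Z\subseteq\Irr(A)$ be compact. Suppose that the spectrum of $\pi(g)$ contains two non-zero points for every $\pi\in Z$. Then there are orthogonal $p,q\in\her(g)_+$ such that $\pi(p)\neq0$ and $\pi(q)\neq0$ for all $\pi\in Z$.
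\end{lemma}
\begin{proof}
Let $I_t$ be the ideal generated by $(g-t)_+$. Given $\pi\in Z$, choose $0<\mu<t<\lambda$ with $\mu$ and $\lambda$ in the spectrum of $\pi(g)$, and a continuous $f\geq0$ supported in $(0,t)$ with $f(\mu)>0$. The ideal $I_t$ is not annihilated by $\pi$, so it acts non-degenerately. Hence $\pi(f(g)zf(g))\neq0$ for some $z\in(I_t)_+$.

By compactness, there are finitely many such triples $(t_j,f_j,z_j)$ and some $\delta>0$ such that
\[
 q_0=\sum_jf_j(g)z_jf_j(g)
\]
satisfies $\|\pi(q_0)\|>\delta$ for all $\pi\in Z$. Put
\[
 q=(q_0-\delta)_+,\qquad p=(\delta-q_0)_+\,g\,(\delta-q_0)_+.
\]
These are orthogonal elements of $\her(g)$, and $\pi(q)\neq0$ on $Z$.

Fix $\pi\in Z$ and put $\lambda=\|\pi(g)\|$. Choose $t'\in(0,\lambda)$ greater than every $t_j$ with $t_j<\lambda$, and a non-zero vector $\xi$ in the spectral subspace of $\pi(g)$ for $(t',\lambda]$. If $t_j\geq\lambda$, then $\pi(z_j)=0$. If $t_j<\lambda$, then $\pi(f_j(g))\xi=0$. Thus $\pi(q_0)\xi=0$, and $\langle\pi(p)\xi,\xi\rangle=\delta^2\langle\pi(g)\xi,\xi\rangle>0$.
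\end{proof}

\begin{theorem}\label{thm:GGP}
Every exact, nowhere scattered $\Cs$-algebra with bounded comparison amplitude has the Global Glimm Property.
\end{theorem}
\begin{proof}
Let $a\in A_+$ and $\epsilon>0$, and put $Z=\{\pi\in\Irr(A):\|\pi(a)\|\geq\epsilon\}$. It suffices to find $w\in\her(a)$ with $w^2=0$ and $\pi(w)\neq0$ for all $\pi\in Z$, since every irreducible representation that annihilates $w$ then annihilates $(a-\epsilon)_+$.

Put $D=\her((a-\epsilon/2)_+)$, and let $u\in\Cs(a)$ be a positive contraction that acts as a unit on $D$. By Lemma \ref{lem:frames}, finitely many frames in $D$ cover $Z$. By Proposition \ref{prop:glue}, there is a self-adjoint $h\in D$ such that $\pi(h)$ does not commute with $\pi(D)$ for any $\pi\in Z$. Rescale so that $\|h\|\leq\frac12$. Then $g=u+h$ is a positive element of $\her(a)$. For $\pi\in Z$, it acts on the essential subspace of $\pi(D)$ as $1+\pi(h)$, which is invertible and not scalar there. Lemma \ref{lem:split} therefore gives orthogonal $p,q\in\her(a)_+$ that are non-zero in every $\pi\in Z$.

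Given $\pi\in Z$, irreducibility provides $r\in pAq$ with $\pi(r)\neq0$. Let $r=v|r|$ be the polar decomposition in $A^{**}$, and choose a frame $(x_1,x_2,e,c)$ in $\her(r^*r)\subseteq\her(q)$ that covers $\pi$. Then $vx_i\in\overline{pAq}$ and $(vx_i)^*(vx_l)=x_i^*x_l$. Also $evx_i=0$, as $qp=0$. So $(vx_1,vx_2,e,c)$ is again a frame that covers $\pi$.

Finitely many frames of this kind cover $Z$. The element $w$ obtained from them by Proposition \ref{prop:glue} lies in $\overline{pAq}$, so $w\in\her(a)$ and $w^2=0$. For $\pi\in Z$, we have $\pi(w+w^*)\neq0$, and hence $\pi(w)\neq0$.
\end{proof}

\section{Pureness and $\Z$-stability}

\subsection{Removing the amplification}\label{sub:comparison}
We keep the assumptions of Section 3, and verify the hypotheses of Theorem \ref{thm:APTV}. Under $m$-comparison and a divisibility assumption, the passage from the Global Glimm Property to pureness was also studied by Seth and Vilalta (\cite{SV}).

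The plan is to fill a definite proportion of a class $x$ by a cone, removing one piece at a time with (O5). Removing $t$ in this way secures only some $t'\ll t$, so we need pieces for which $\hat t$ and $\hat t'$ are comparable.

\begin{lemma}\label{lem:smooth}
For $v'\ll v$ in $\Cu(A)$ and $\eta\in(0,1]$, there are $t'\ll t\leq v$ such that both $\hat v'$ and $\hat t$ are at most $4M^2\hat t'+\eta\hat v$.
\end{lemma}
\begin{proof}
By Corollary \ref{cor:ranks}, there are $y'\ll y$ with
\[
 \hat v'\leq\hat y\leq\hat y'+\frac{\eta}{2M}\hat v\leq2\hat v.
\]
Thus $y\leq2Mv$. By Lemma \ref{lem:compress}, there is $t\leq v$ with $t\leq2My$ and $y'\ll2Mt$. Choose $t'\ll t$ with $y'\leq2Mt'$. Then $\hat v'$ and $\hat t$ are both at most $2M\hat y$, and $2M\hat y\leq4M^2\hat t'+\eta\hat v$.
\end{proof}

\begin{lemma}\label{lem:avoid}
If $u'\ll u$ and $ku\leq c+s$ in $\Cu(A)$, then there are $v'\ll v$ with $kv\leq c$ and $u'\leq v'+ks$.
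\end{lemma}
\begin{proof}
Write $u=[a]$ and choose $\epsilon>0$ with $u'\ll[(a-\epsilon)_+]$. By \eqref{eq:decomp} in $\M_k(A)$, we have $(a-\epsilon)_+\otimes1_k=P+Q$, where $P,Q\geq0$, $[P]\leq c$ and $[Q]\leq s$. Let $G$ be the sum of the diagonal entries of $Q$. Then $[G]\leq ks$ and $Q\leq kG\otimes1_k$. So $h=(a-\epsilon)_+-kG$ satisfies $h\otimes1_k\leq P$. Multiplying on both sides by $h_+\otimes1_k$ shows that $h_+\otimes1_k\precsim P$. Hence $v=[h_+]$ satisfies $kv\leq c$. As $(a-\epsilon)_+\leq h_++kG$, we have $u'\ll v+ks$, and a suitable $v'\ll v$ exists.
\end{proof}

\begin{proposition}\label{prop:large}
For $x'\ll x$ in $\Cu(A)$, $k\in\N$ and $\eta\in(0,1]$, there is $u\in\Cu(A)$ with
\[
 ku\leq x,\qquad\hat x'\leq4M^2k^3\hat u+\eta\hat x.
\]
\end{proposition}
\begin{proof}
Write $x=[a]$, and choose a positive contraction $e\in\Cs(a)$ with $\hat x'(\tau)\leq\tau(e)$ for all $\tau\in\Tl(A)$. By Lemma \ref{lem:cones}(ii), we can apply Lemma \ref{lem:minimax}, with tolerance $\eta/3$, to the elements $e-\phi(1)$, where $\phi:\M_k\to\her(a)$ is a cone. Let $\phi_1,\dots,\phi_L$ be the resulting cones, and put
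\[
 u_l=[\phi_l(e_{11})],\qquad u_l'=\big[\big(\phi_l(e_{11})-\tfrac{\eta}{3k}\big)_+\big].
\]
Then $u'_l\ll u_l$ and $ku_l\leq x$. Also $\tau(\phi_l(1))\leq k\hat u_l'(\tau)+\frac\eta3\hat x(\tau)$, so
\begin{equation}\label{eq:family}
 \hat x'\leq\frac kL\sum_{l=1}^L\hat u_l'+\frac{2\eta}3\hat x.
\end{equation}

Put $\eta'=\eta/(3k^3L)$ and $c_0=x$. We construct $t_l'\ll t_l$ and $c_l$ inductively so that
\begin{equation}\label{eq:greedy}
 k\sum_{j\leq l}t_j'+c_l\leq x\leq k\sum_{j\leq l}t_j+c_l.
\end{equation}
Suppose that this holds for $l-1$. As $ku_l\leq x$, Lemma \ref{lem:avoid} gives $v_l'\ll v_l$ with
\[
 kv_l\leq c_{l-1},\qquad u_l'\leq v_l'+k^2\sum_{j<l}t_j.
\]
In particular, $v_l\leq x$. By Lemma \ref{lem:smooth}, there are $t_l'\ll t_l\leq v_l$ such that $\hat v_l'$ and $\hat t_l$ are at most $4M^2\hat t_l'+\eta'\hat x$. By (O5), there is $c_l$ with $kt_l'+c_l\leq c_{l-1}\leq kt_l+c_l$. This gives \eqref{eq:greedy}.

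Now put $u=\sum_lt_l'$. Then $ku\leq x$ and, for every $l$,
\[
 \hat u_l'\leq k^2\sum_{j\leq l}\big(4M^2\hat t_j'+\eta'\hat x\big)\leq4M^2k^2\hat u+\frac{\eta}{3k}\hat x.
\]
Substituting this into \eqref{eq:family} completes the proof.
\end{proof}

The Global Glimm Property lets us absorb the error term.

\begin{proposition}\label{prop:comparison}
Put $n=8M^6$. If $x,y\in\Cu(A)$ satisfy $n\hat y\leq\hat x$, then $y\leq x$.
\end{proposition}
\begin{proof}
Let $y'\ll y$. As $ny\leq Mx$, there are $x'\ll x''\ll x$ with $ny'\leq Mx'$. By Theorem \ref{thm:GGP}, there is $w_2$ with $2Mw_2\leq x$ and $x''\ll\infty w_2$. Choose $w\ll w_1\ll w_2$ and $K\in\N$ with $x''\leq Kw$. Apply (O5) to $Mw_1+Mw_2\leq x$, with $Mw\ll Mw_1$ and $Mw_1\ll Mw_2$. This gives $d$ such that
\[
 Mw+d\leq x\leq Mw_1+d,\qquad Mw_1\leq d.
\]
In particular, $x''\leq2d$. By Lemma \ref{lem:compress}, there are $t'\ll t\leq d$ with $x'\leq2t'$ and $t\leq2x''\leq2Kw$.

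Proposition \ref{prop:large}, applied to $t'\ll t$ with $k=M$ and $\eta=1/(2K)$, gives $u$ with $Mu\leq d$ and $\hat t'\leq4M^5\hat u+\hat w$. Therefore
\[
 n\hat y'\leq2M\hat t'\leq n(\hat u+\hat w).
\]
It follows that $y'\leq Mu+Mw\leq d+Mw\leq x$. As $y'\ll y$ was arbitrary, $y\leq x$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:Pure}]
An exact pure $\Cs$-algebra is nowhere scattered and has comparison amplitude at most $2$, as recalled in Section 1.

Conversely, let $A$ be exact and nowhere scattered, with comparison amplitude at most $M$, and put $n=8M^6$. Suppose that each of $y_1,\dots,y_n$ satisfies $(k+1)x\leq ky_j$ for some $k$. Then $n\hat x\leq\sum_j\hat y_j$, so $x\leq\sum_jy_j$ by Proposition \ref{prop:comparison}. Thus $\Cu(A)$ has $(n-1)$-comparison.

Given $x'\ll x$ and $k\in\N$, Corollary \ref{cor:ranks} with $\alpha=\eta=1/(2nk)$ gives $y$ with $nk\hat y\leq\hat x$ and $\hat x'\leq2nk\hat y$. Then $ky\leq x$ by Proposition \ref{prop:comparison}, and $x'\leq2nkMy$. Thus $\Cu(A)$ is $2nM$-almost divisible. By Theorem \ref{thm:APTV}, $A$ is pure.
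\end{proof}

The nuclear input comes from two recent preprints. For simple algebras, part (i) is also proved in \cite{EHSSTW}.

\begin{theorem}[\cite{OA1,OA2}]\label{thm:OA}
Let $A$ be a separable nuclear $\Cs$-algebra.
\begin{enumerate}[(i)]
\item Suppose that $\Cu(A)$ is almost unperforated and that, for all $x\in\Cu(A)$ and $N\in\N$, there is $u\in\Cu(A)$ with $Nu\leq x\leq(N+1)u$. Then $A\cong A\otimes\Z$.
\item The nuclear dimension of $A\otimes\Z$ is at most one.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Nuclear $\Cs$-algebras are exact, so $A$ is pure by Theorem \ref{thm:Pure}. In particular, $\Cu(A)$ is almost unperforated, and $A$ has strict comparison by traces. Theorem \ref{thm:strict} supplies the remaining hypothesis of Theorem \ref{thm:OA}(i), so $A$ is $\Z$-stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TW}]
Condition (ii) implies (i) by Theorem \ref{thm:OA}(ii), and it implies (iii) by \cite[Theorem 4.5]{Ro}. Nuclear dimension at most $m$ implies $m$-comparison by \cite{Rob}, so (i) implies (iv). Condition (iii) is the case $m=0$ of (iv). The implication (iv) $\Rightarrow$ (v) was recalled in Section \ref{sub:traces}, and (v) $\Rightarrow$ (ii) is Theorem \ref{thm:Main}.
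\end{proof}

The implication (iii) $\Rightarrow$ (ii) on its own needs only Theorems \ref{thm:strict} and \ref{thm:OA}(i). For simple algebras, \cite[Theorem B]{CE} shows that stabilised property $\Gamma$ is a consequence of each of the conditions in Theorem \ref{thm:TW}.

We end with the limits of the method. It does not decide the Global Glimm Problem in general, because Lemma \ref{lem:key} needs comparison. Theorem \ref{thm:strict} holds without exactness, but Lemma \ref{lem:round} relies on the additivity of traces, and we have no substitute for it for quasitraces. This leaves the following question for non-exact algebras.

\begin{question}
Is every nowhere scattered $\Cs$-algebra with almost unperforated Cuntz semigroup pure?
\end{question}

\end{document}
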